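\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{rmks}{\begin{trivlist}\item[]{\bf Remarks:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}

\def\Ext{\mathop{\rm Ext}\nolimits}
\def\Gr{\mathop{\rm Gr}\nolimits}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\II}{{\mathcal I}}

\begin{document}
\title{A non-K\"ahler complex structure\\ on the Klein quadric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The theorem of Hirzebruch and Kodaira \cite{HK}, completed by Yau \cite{Y}, says that a K\"ahler manifold diffeomorphic to $\PP^n$ is biholomorphic to it. Brieskorn \cite{Br} proved the same for the quadric $Q_n$, $n\ge 3$, apart from a possible exception with ample canonical bundle when $n$ is even. It is a classical problem whether the K\"ahler hypothesis is needed in such statements. For the Klein quadric $Q_4$, which is the Grassmannian $\Gr(2,4)$ of planes in $\C^4$, Nakamura \cite{N} showed that it can be weakened: uniqueness persists for Moishezon manifolds on which a generator of the Picard group has enough sections.

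In this paper we show that the hypothesis cannot be dropped. The smooth manifold underlying $\Gr(2,4)$ has complex structures which are not bimeromorphic to any K\"ahler manifold. Their first Chern class is twice a generator instead of four times, and their Todd genus is zero.

The closest earlier results are consequences of the complex structure on $S^6$ found by Alp\"oge and Claude \cite{AC}, of which Engel \cite{E} has given a self-contained account. Bimeromorphic modifications of this threefold give non-standard structures on $\PP^3$ and $Q_3$ (see \cite{LLZ}). The quadrics $Q_5$ and $Q_6$ have long been known to be the projective bundles $\PP(T)$ and $\PP(T\oplus\C)$ over $S^6$ (see \cite{KT} for the first), so they also acquire such structures. Neither argument reaches $Q_4$. It is not a fibre bundle over $S^6$, since the fibre would be a connected surface of Euler number $3$. As far as we know, no non-K\"ahler complex structure has previously been found on a complex Grassmannian other than a projective space.

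Our structure comes with a holomorphic map to the six-sphere whose fibres are projective lines, except for two which are planes. It is built from a curve of genus two in the sphere and a pair of holomorphic differentials. The Serre construction turns these into a vector bundle of rank three, with a section vanishing at the two zeros of the first differential. The section cuts out a smooth hypersurface in a $\PP^2$-bundle. We then show that the diffeomorphism type of such a hypersurface depends only on the number of zeros, and identify it, when there are two, by using the cross product on $\R^7$.

Curves of higher genus give an application: simply connected complex fourfolds with $b_2=1$, no odd cohomology, and a definite intersection form of any positive even rank. The method does not apply to $Q_n$ for $n\ge 7$, and we prove nothing about those quadrics.

\section{The six-sphere}
\subsection{The complex structure}\label{sphere}

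Let $D$ be the del Pezzo surface of degree six. Its six $(-1)$-curves form a hexagon. We need the following result, for which see Sections 2 and 4 of \cite{E}.

\begin{thm}[\cite{AC},\cite{E}]\label{six}
There is a compact complex threefold $S$, diffeomorphic to $S^6$, with a holomorphic map $f:S\rightarrow\PP^1$ such that
\begin{itemize}
\item all but finitely many fibres are two-dimensional complex tori;
\item one fibre $W$ is a reduced normal crossing divisor, obtained from $D$ by identifying each side of the hexagon with the opposite side.
\end{itemize}
\end{thm}

In what follows $S$ is any threefold with these properties. The examples of Viaclovsky \cite{V} serve equally well. Write $K$ for the canonical bundle of $S$, and
$$\nu:D\rightarrow S$$
for the normalization of $W$ followed by its inclusion. Since $W$ has normal crossings, $\nu$ is an immersion.

\subsection{Curves}

Although $S$ has no second cohomology, the surface $D$ supplies it with many curves.

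\begin{prp}\label{curve}
For each $g\ge 2$ there is a smooth connected curve in $D$ of genus $g$ which is embedded in $S$ by $\nu$.
\end{prp}
\begin{prf}
Contracting two opposite sides of the hexagon gives a map $D\rightarrow\PP^1\times\PP^1$. The contracted sides and the six vertices have finite image. A general curve $C$ of bidegree $(2,g+1)$ is smooth and connected, has genus $g$, and misses this finite set. We may therefore regard it as a curve in $D$.

Away from the vertices and the contracted sides, the pairs of distinct points identified by $\nu$ form a one-dimensional algebraic family. The linear system is very ample on $\PP^1\times\PP^1$, so the curves through any one such pair form a subspace of codimension two. Hence a general $C$ contains no such pair, and $\nu$ restricts to an injective immersion on it.
\end{prf}

We fix such a curve $C\subset S$, with ideal sheaf $\II$ and canonical bundle $K_C$.

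\section{A vector bundle}
\subsection{The obstruction}

The Serre construction starts from extensions of $\II$ by line bundles. For curves in projective threefolds it is described in \cite{Ha}, and in higher rank in \cite{Ar}. Its obstruction lies in an $H^2$, which is usually removed by a vanishing theorem. Here we use instead the fact that $C$ lies on a rational surface.

The sheaf ${\mathcal E}xt^q(\OO_C,K)$ is $K_C$ for $q=2$ and is zero otherwise. Thus $\Ext^2(\OO_C,K)=H^0(C,K_C)$, and the ideal sequence of $C$ gives an exact sequence
\begin{equation}
\Ext^1(\II,K)\longrightarrow H^0(C,K_C)\stackrel{\beta}{\longrightarrow} H^2(S,K).
\label{ext}
\end{equation}
The first map takes an extension to its local class in ${\mathcal E}xt^1(\II,K)\cong K_C$. Under Serre duality, $\beta$ is the transpose of the restriction map $H^1(S,\OO)\rightarrow H^1(C,\OO)$. In other words, up to a constant factor, $\beta(\xi)$ is the Dolbeault class of the current of type $(3,2)$
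$$\alpha\mapsto\int_C\xi\wedge\alpha.$$
We test this current against closed forms, as is done for points on a surface in \cite{GH}, Chapter 5 and \cite{Hi}, Section 3.

\begin{prp}\label{obs}
The map $\beta$ is zero.
\end{prp}
\begin{prf}
Let $\alpha$ be a $\bar\partial$-closed $(0,1)$-form on $S$. Since $H^1(D,\OO)=0$, we have $\nu^*\alpha=\bar\partial\varphi$ for a smooth function $\varphi$ on $D$. The inclusion of $C$ factors through $D$, so for any holomorphic differential $\xi$
$$\int_C\xi\wedge\alpha=\int_C\xi\wedge\bar\partial\varphi=-\int_C d(\varphi\xi)=0.$$
Serre duality, which holds on any compact complex manifold, now gives $\beta(\xi)=0$.
\end{prf}

\subsection{A section and its zeros}

The canonical system of $C$ has no base points. So we can choose a differential $\xi_1$ with $2g-2$ simple zeros, and a second one $\xi_2$ which vanishes at none of them.

\begin{prp}\label{bundle}
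There is a holomorphic vector bundle $V$ of rank three on $S$, with a holomorphic section $s$ which vanishes exactly at the zeros of $\xi_1$. Each zero of $s$ is nondegenerate.
\end{prp}
\begin{prf}
By (\ref{ext}) and Proposition \ref{obs}, both differentials lift to $\Ext^1(\II,K)=\Ext^1(\II\otimes K^{-1},\OO)$. The two lifts define an extension of coherent sheaves
$$0\rightarrow\OO\oplus\OO\rightarrow V\rightarrow\II\otimes K^{-1}\rightarrow 0.$$
Let $s$ be the image of $(0,1)$. Outside $C$ this is an exact sequence of vector bundles, so there $V$ is locally free and $s$ has no zeros.

Near a point of $C$, take coordinates $(x,y,z)$ on a polydisc in which $C$ is given by $x=y=0$, and trivialize $K$. The ideal has the resolution
$$0\rightarrow\OO\stackrel{(-y,x)}{\longrightarrow}\OO^2\stackrel{(x,y)}{\longrightarrow}\II\rightarrow 0,$$
and the extension is the pushout of this sequence by its local class. Hence
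$$V\cong\OO^4/\OO\cdot(-y,\,x,\,a_1(z),\,a_2(z)),$$
where $\xi_j=a_j(z)dz$ up to a common unit. In this description $s$ is the class of $(0,0,0,1)$.

Since $a_1$ and $a_2$ have no common zero, the vector $(-y,x,a_1,a_2)$ vanishes nowhere, and $V$ is locally free. The section $s$ vanishes precisely where that vector is proportional to $(0,0,0,1)$, which is where $x=y=a_1=0$. Near such a point $a_2$ is a unit, so the first three basis vectors of $\OO^4$ give a frame of $V$. In this frame
$$s=-a_2^{-1}(-y,\,x,\,a_1(z)).$$
The zero of $a_1$ is simple, so the derivative of $s$ there is invertible.
\end{prf}

\section{A hypersurface}
\subsection{Definitions}

This section is differential topology. Let $E$ be a smooth complex vector bundle of rank three over the oriented sphere $S^6$. Call a smooth section $s$ {\it simple} if, at each zero $p$, its derivative $T_pS^6\rightarrow E_p$ is an orientation-preserving real isomorphism. The number of zeros is then $c_3(E)[S^6]$. A holomorphic section with nondegenerate zeros is simple.

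Let $\PP(E^*)$ be the bundle of lines in $E^*$, and $H$ the dual of its tautological line bundle. Evaluation on $s$ is a section of $H$, with zero set
$$Z(E,s)=\{(p,[u])\in\PP(E^*):u(s(p))=0\}.$$
If $s$ is simple, this section of $H$ is transverse to zero: where $s(p)\ne 0$ we can vary $u$, and where $s(p)=0$ we can vary $p$. So $Z(E,s)$ is a closed $8$-manifold. Its projection $\pi$ to the sphere has fibre $\PP^2$ over each zero of $s$, and is a $\PP^1$-bundle over the rest.

\subsection{Deforming the section}

\begin{prp}\label{deform}
Let $s_0$ and $s_1$ be simple sections of $E_0$ and $E_1$, each with exactly $d>0$ zeros. Then $Z(E_0,s_0)$ and $Z(E_1,s_1)$ are diffeomorphic.
\end{prp}
\begin{prf}
Complex bundles of rank three on $S^6$ are classified by $\pi_5(U(3))\cong\Z$, and by Bott's theorem a generator has $c_3=\pm2$. So $c_3$ determines the bundle, and we may assume that $E_0=E_1=E$.

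It is enough to join $s_0$ to $s_1$ by a smooth path $s_t$ of simple sections. The manifolds $Z(E,s_t)$ are then the fibres of a proper submersion onto $[0,1]$, and Ehresmann's theorem applies.

We first make the sections agree near their zeros. An isotopy of the sphere carries the zeros of $s_0$ to those of $s_1$, and it lifts to $E$ by parallel transport. We may thus assume that the zeros coincide. In a chart and trivialization about a zero, $s_0^{-1}\circ s_1$ is the germ of an orientation-preserving diffeomorphism. Such a germ is realized at the end of an isotopy which is supported in the chart and fixes the point. Composing $s_0$ with this isotopy makes it equal to $s_1$ near the zero.

Using the common section as a coordinate and rescaling, we now have disjoint balls $\{w\in\R^6:|w|\le 2\}$ about the zeros on which $s_0(w)=s_1(w)=w$. Let $\Sigma$ be the complement of the corresponding open unit balls. Over $\Sigma$ we have two sections of a bundle with fibre $\R^6\setminus\{0\}\simeq S^5$, and they agree on $\partial\Sigma$. For any coefficient group $G$, excision gives
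$$H^j(\Sigma,\partial\Sigma;G)=0\quad(2\le j\le 5),\qquad H^6(\Sigma,\partial\Sigma;G)=G.$$
The only obstruction to a homotopy through nowhere vanishing sections, relative to $\partial\Sigma$, is therefore the difference class
$$\delta(s_0,s_1)\in H^6(\Sigma,\partial\Sigma;\pi_6(S^5))=\Z/2.$$

If this class is non-zero, we change it by rotating the section about one of its zeros. Let $\gamma:[0,1]\rightarrow SO(5)\subset SO(6)$ be a smooth loop at the identity which generates $\pi_1(SO(5))$. Let $\chi:[0,2]\rightarrow[0,1]$ be smooth and non-increasing, equal to $1$ near $[0,1]$ and to $0$ near $2$. On one of the balls replace $s_1$ by
$$w\mapsto\gamma\big(t\chi(|w|)\big)\,w,\qquad 0\le t\le 1,$$
and leave it unchanged elsewhere. This is a path of simple sections from $s_1$ to a section $s_2$.

The sections $s_1$ and $s_2$ differ only in the shell $1<|w|<2$, where $s_2/|s_2|$ traces out the loop $\gamma$, reversed, of based maps $S^5\rightarrow S^5$. So $\delta(s_1,s_2)$ is the image of $[\gamma]$ under the $J$-homomorphism $\pi_1(SO(5))\rightarrow\pi_6(S^5)$. This image is the suspended Hopf map, which is non-zero. Difference classes are additive, and hence $\delta(s_0,s_2)=0$.

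We may therefore assume that the obstruction vanishes. The resulting homotopy can be taken smooth and stationary near $\partial\Sigma$. Extending it by the fixed section $w$ over the unit balls gives the required path.
\end{prf}

\subsection{The cross product}

It remains to recognize one example with $d=2$. Write $\Gr_2^+(\R^{n+2})$ for the Grassmannian of oriented planes. Sending an oriented orthonormal basis $(u,v)$ to $[u+iv]$ identifies it with $Q_n\subset\PP^{n+1}$.

The cross product on $\R^7$, the imaginary octonions, is bilinear and skew. For an orthonormal pair $(u,v)$, the product $u\times v$ is a unit vector orthogonal to both, and $u\times(u\times v)=-v$. Consequently $J_pv=p\times v$ makes the tangent bundle $T$ of the unit sphere into a Hermitian bundle of rank three. We orient the sphere by $J$.

Fix a unit vector $e\in\R^7$ and consider the vector field
$$\sigma(p)=e-\langle e,p\rangle p.$$
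Its zeros are $\pm e$, where its derivative is $\mp 1$. In dimension six both of these preserve orientation, so $\sigma$ is a simple section of $T$ with two zeros.

\begin{prp}\label{model}
The manifold $Z(T,\sigma)$ is diffeomorphic to $Q_4$.
\end{prp}
\begin{prf}
We start from the classical fibration of $Q_5$ over $S^6$. Let $(u,v)$ be an oriented orthonormal basis of a plane in $\R^7$. The point $p=u\times v$ depends only on the oriented plane, and $p\times u=v$. So the plane is a complex line in $T_p$. Conversely, a complex line in $T_p$ has an oriented orthonormal basis $(u,p\times u)$, and $u\times(p\times u)=p$. These constructions are smooth and mutually inverse, which gives
$$\Gr_2^+(\R^7)\cong\PP(T).$$

The Hermitian metric identifies $\PP(T)$ with $\PP(T^*)$. Under this identification, $Z(T,\sigma)$ consists of the complex lines $\ell\subset T_p$ which are Hermitian-orthogonal to $\sigma(p)$. Since $\ell$ is invariant under $J_p$, this is the same as being orthogonal to $\sigma(p)$ in the real sense. Since $\ell$ is also orthogonal to $p$, it is the same as being orthogonal to $e$. Thus $Z(T,\sigma)$ is the submanifold $\Gr_2^+(e^{\perp})\cong Q_4$.
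\end{prf}

\section{The Klein quadric}
\subsection{Chern classes}\label{chern}

Return to the holomorphic pair $(V,s)$ of Proposition \ref{bundle}, and put
$$Z=Z(V,s),\qquad d=2g-2.$$
Then $Z$ is a smooth divisor in the complex manifold $\PP(V^*)$. It is therefore a compact complex fourfold, and $\pi:Z\rightarrow S$ is holomorphic.

Let $h=c_1(H)$, and let $\eta$ be the pull-back of the positive generator of $H^6(S,\Z)$. The pull-backs of $c(S)$ and $c(V)$ are $1+2\eta$ and $1+d\eta$. By the Euler sequence, the vertical tangent bundle of $\PP(V^*)$ has total Chern class
$$c(V^*\otimes H)=(1+h)^3-d\eta.$$
That bundle has rank two, so $h^3=d\eta$. The normal bundle of $Z$ is $H$, and we obtain
\begin{equation}
c(Z)=\frac{(1+2\eta)(1+3h+3h^2)}{1+h}=1+2h+h^2+(2-d)\eta+(d+4)h\eta.
\label{total}
\end{equation}
Here $h\eta[Z]=1$, because $H$ has degree one on a general fibre of $\pi$. In particular $h$ is a primitive class on $Z$.

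The non-zero effective divisor $\pi^*W$ has trivial cohomology class, since $H^2(S,\Z)=0$. Its pull-back to any smooth modification of $Z$ has the same properties, so no such modification is K\"ahler. A compact manifold bimeromorphic to a K\"ahler manifold does have a K\"ahler modification, so $Z$ is not bimeromorphic to one.

\subsection{The result}

Now take $g=2$, and choose an orientation-preserving diffeomorphism from $S$ to the unit sphere in $\R^7$. Both $s$ and $\sigma$ are simple sections with two zeros. Propositions \ref{deform} and \ref{model} give diffeomorphisms
$$Z=Z(V,s)\cong Z(T,\sigma)\cong Q_4,$$
and the Pl\"ucker embedding identifies $Q_4$ with $\Gr(2,4)$. Putting $d=2$ in (\ref{total}), we have proved:

\begin{thm}\label{main}
There is a compact complex manifold $Z$ which is diffeomorphic to $\Gr(2,4)=Q_4$ and is not bimeromorphic to any K\"ahler manifold. For a generator $h$ of $H^2(Z,\Z)$, its total Chern class is
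$$c(Z)=1+2h+h^2+3h^4.$$
\end{thm}

\begin{rmks}
\noindent 1. The standard structure has total Chern class
$$(1+h)^6/(1+2h)=1+4h+7h^2+6h^3+3h^4.$$
Since $h^4[Z]=2$, the Chern number $c_1^4$ is $32$ for $Z$ and $512$ for the quadric. So $Z$ is not a deformation of the quadric, and no diffeomorphism makes the two almost complex structures homotopic. The Todd genus of $Z$ is
$$\frac{-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4}{720}=\frac{-32+32+6+0-6}{720}=0.$$

\noindent 2. The class $\eta$ shows the limit of the method. Suppose that a smooth map $Q_n\rightarrow S^6$ has a regular fibre which is non-zero in rational homology. The dual class in $H^6$ then has square zero. For $n\ge 7$ this is impossible, since $H^6$ is spanned rationally by $h^3$ and $h^6\ne 0$.
\end{rmks}

\subsection{Recovering the sphere}

Different complex six-spheres give different complex structures on the Grassmannian.

\begin{prp}
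Let $Z$ and $Z'$ be constructed as above over threefolds $S$ and $S'$ with the properties in Theorem \ref{six}. Any biholomorphism $F:Z\rightarrow Z'$ covers a biholomorphism $S\rightarrow S'$.
\end{prp}
\begin{prf}
The fibres of $f':S'\rightarrow\PP^1$ are null-homologous, so $f'$ is constant on every irreducible compact curve. Tori contain no rational curves. Hence all the rational curves of $S'$ lie in a finite union $A$ of fibres.

For a dense set of points $p\in S$, the rational curve $F(\pi^{-1}(p))$ is not contained in $\pi'^{-1}(A)$, and so $\pi'$ maps it to a point. By continuity $\pi'F$ is constant on every one-dimensional fibre of $\pi$. Near a zero of $s$, suitable coordinates present $Z$ as
$$\{(w,[u])\in\C^3\times\PP^2: u_1w_1+u_2w_2+u_3w_3=0\}.$$
Every line in the central $\PP^2$ is thus a limit of one-dimensional fibres, and $\pi'F$ is constant on this plane too.

It follows that $\pi'F=G\pi$ for a continuous map $G:S\rightarrow S'$. This map is holomorphic away from the zeros of $s$, where $\pi$ has local sections, and hence everywhere by Riemann's extension theorem. The same argument for $F^{-1}$ provides its inverse.
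\end{prf}

\section{An application}

Nothing in the construction of $Z$ restricts the genus. Letting it grow gives infinitely many homotopy types which agree with the Klein quadric in all Betti numbers but the middle one.

\begin{prp}
For every even $d>0$ there is a simply connected compact complex fourfold with torsion-free cohomology and Betti numbers
$$1,\ 0,\ 1,\ 0,\ d,\ 0,\ 1,\ 0,\ 1,$$
whose intersection form is the standard positive definite form on $\Z^d$. It is not bimeromorphic to a K\"ahler manifold.
\end{prp}
\begin{prf}
Take $Z$ with $2g-2=d$, and let $\Pi_1,\dots,\Pi_d$ be the planes over the zeros of $s$. They have real codimension four, and their complement is a $\PP^1$-bundle over a sphere with $d$ points removed. So $Z$ is simply connected.

The non-zero direct images $R^q\pi_*\Z$ are the constant sheaf $\Z$ for $q=0$, the constant sheaf generated by $h$ for $q=2$, and a skyscraper with stalk $\Z$ at each zero for $q=4$. All the terms of the Leray spectral sequence therefore have even total degree, and it degenerates. This gives the stated cohomology, and shows that restriction is an isomorphism
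$$H^4(Z,\Z)\cong\bigoplus_iH^4(\Pi_i,\Z).$$
Hence the classes of the $\Pi_i$ form a basis of $H_4(Z,\Z)$.

The planes are disjoint. By the local equation above, the normal bundle of each is the kernel of $\OO^3\rightarrow H$, with total Chern class $1-h+h^2$. So each plane has self-intersection $1$, and the basis is orthonormal. The last assertion was proved in Section \ref{chern}.
\end{prf}

\end{document}
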